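\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\re}{{\mathbb R}}
\newcommand{\lo}{\rightarrow}
\newcommand{\black}{{\blacksquare}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{\bf A Menger--N\"obeling theorem for \\ actions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a countable amenable group $G$ act on a compact metric space $X$ with dynamical dimension less than $k/2$. We prove that almost every map $X\lo[0,1]^k$ induces an equivariant embedding of $X$ into the shift $([0,1]^k)^G$. Nothing else is assumed about the group or the action, and the constant $1/2$ is optimal.
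\\\\
{\bf Keywords:} Dynamical Dimension, Mean Dimension, Amenable Groups
\\
{\bf Math. Subj. Class.:} 37B05 (54F45, 43A07)
\end{abstract}

\section{Introduction}

By the Menger--N\"obeling theorem \cite{hw}, almost every map from a compact metric space of dimension less than $k/2$ to the cube $[0,1]^k$ is an embedding. We extend this theorem to all actions of all countable amenable groups.

\begin{theorem}
\label{main}
Let a countable amenable group $G$ act on a compact metric space $X$ with $\dim(X,G)<k/2$. Then for almost every map $f:X\lo[0,1]^k$ the induced map $f^G:X\lo([0,1]^k)^G$ is an embedding.
\end{theorem}

Here $f^G(x)=(f(gx))_{g\in G}$, the words ``almost every'' refer to a dense $G_\delta$ set, and $\dim(X,G)$ is Meyerovitch's dynamical dimension \cite{meyerovitch}, recalled in Section \ref{dimension}. For a trivial action it is the covering dimension of $X$. A $d$-dimensional polyhedron that does not embed into $\re^{2d}$ therefore shows, for each $G$, that neither the constant $1/2$ nor the strict inequality can be improved. For $G=\z$ minimal examples are given in \cite{lt}.

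The embedding problem was first studied in terms of mean dimension. Lindenstrauss \cite{lindenstrauss} embedded minimal $\z$-actions with $\mdim X<k/36$. The constant $1/2$ was reached by Gutman and Tsukamoto \cite{gt}, and for $\z^n$-actions with the marker property by Gutman, Qiao and Tsukamoto \cite{gqt}. Levin \cite{levin} gave an elementary proof for minimal $\z$-actions, which is our point of departure. For amenable groups, Naryshkin \cite{naryshkin} obtained the constant $1/2$ for free actions having both the uniform Rokhlin property and comparison, and Gutman and Liu \cite{gutman-liu} proved the generic version of his theorem. Finite-dimensional spaces are treated in \cite{glm}.

For general actions mean dimension is not enough: Dranishnikov and Levin \cite{dl} found a free $\z$-action of mean dimension zero that embeds into no cubical shift. Meyerovitch \cite{meyerovitch} then introduced $\dim(X,G)$. Under the hypothesis of Theorem \ref{main} he showed that a generic $f^G$ is an isomorphism for every invariant measure, and he deduced the theorem for distal actions. Shi \cite{shi} proved it for $G=\z$ by a linear-algebraic method that relies on the order of the integers. Combined with \cite[Proposition 3.1 and Theorems 5.1, 8.1, 9.2]{meyerovitch}, Theorem \ref{main} gives the following.

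\begin{corollary}
Let a countable amenable group $G$ act on a compact metric space $X$.

(1) The action embeds into some cubical shift if and only if $\dim(X,G)<\infty$.

(2) If it has the small boundary property, then it embeds into $[0,1]^G$.

(3) If it has the uniform Rokhlin property and $\mdim X<k/2$, then it embeds into $([0,1]^k)^G$. Thus comparison can be dropped from the theorems of \cite{naryshkin,gutman-liu}.
\end{corollary}

The proof of Theorem \ref{main} is self-contained and uses no Rokhlin towers. With Kolmogorov's covers we first perturb $f$ so that, whenever two distant points are not separated by $f^G$, one of them lies in a closed set $A$ of very small capacity. Here the capacity $\capa A$ is the supremum of $\mu(A)$ over the invariant probability measures. Each visit of an orbit to $A$ must then be recorded somewhere else along the orbit. Level functions built from a free group of M\"obius maps provide places where a bounded number of real values can be recorded safely. The next theorem distributes the visits among these places.

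\begin{theorem}
\label{transport}
Let $G$ be a finitely generated amenable group, $W\subset G$ a finite set and $N$ a natural number. There is $\delta>0$ with the following property. If $G$ acts on a compact metric space $X$ and $A\subset X$ is closed with $\capa A<\delta$, then there is a finite $K\subset G$ such that for every open $B\subset X$ with $KA\subset W^{-1}B$ one can find finitely many open sets $V_{\nu,t}$, $1\le\nu\le N$, $t\in G$, for which
$$A\subset\bigcup_t V_{\nu,t}\ \text{ for every }\nu,\qquad tV_{\nu,t}\subset B,$$
and no point belongs to more than $7$ of the sets $tV_{\nu,t}$.
\end{theorem}

For zero-dimensional spaces a sharper comparison theorem was proved by Glasner and Liu \cite{glasner-liu}. We borrow their scheme of repeatedly trading three copies of the source for two copies of the target. The point of Theorem \ref{transport} is that the multiplicity is an absolute constant, although $X$ may be infinite-dimensional.

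We do not obtain finite-to-one maps in the range $k/2\le\dim(X,G)<k$. For $\z$-actions with the marker property see \cite{levin,gutman-wang}.

Sections \ref{notations} and \ref{dimension} fix the notation and recall dynamical dimension. Section \ref{orientations} contains a combinatorial proposition, from which Theorem \ref{transport} is derived in Section \ref{proof-transport}. Sections \ref{kolmogorov} and \ref{level} deal with Kolmogorov's covers and with level functions. Theorem \ref{main} is proved in Section \ref{proof-main}.

\section{Notations}
\label{notations}

Spaces are compact metric and maps are continuous. The group $G$ is countable and amenable, it acts on the left, and its identity is denoted by $1$. For $K\subset G$ and $A\subset X$ we put $KA=\bigcup_{g\in K}gA$. When a point $x$ is given, the elements of $G$ are called {\bf sites}, and we think of the site $g$ as carrying the point $gx$. Counting is always done over sites, so stabilizers play no role.

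A statement holds for {\bf sufficiently invariant} $W$ if there are a finite $K\subset G$ and $\eta>0$ such that it holds for all finite $W\subset G$ with $|KW\setminus W|<\eta|W|$. Supports of functions are closed. If $G$ is finitely generated, $S$ denotes a finite symmetric generating set containing $1$.

\section{Dynamical dimension}
\label{dimension}

For a finite open cover $\cV$ of $X$ let $\ord(\cV,x)$ be the number of elements of $\cV$ containing $x$, minus one. Following \cite{meyerovitch}, set
$$\dim(X,G)=\sup_{\cU}\ \inf_{\cV}\ \sup_\mu\int\ord(\cV,x)\,d\mu(x),$$
where $\cU$ runs over the finite open covers, $\cV$ over the finite open covers refining $\cU$, and $\mu$ over the invariant probability measures.

We will use two standard facts, both obtained by taking weak limits of measures. First, if $\varphi\ge0$ is bounded and upper semicontinuous and $\sup_\mu\int\varphi\,d\mu<c$, then
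\begin{equation}
\label{uniform}
\sum_{g\in W}\varphi(gx)<c|W|\quad\text{for all $x\in X$ and all sufficiently invariant $W$.}
\end{equation}
Second, a closed set of capacity less than $c$ has a closed neighborhood of capacity less than $c$.

\section{Local orientations}
\label{orientations}

Let $T\subset G$ be a finite symmetric set containing $1$ and let $J$ be a finite set. A {\bf $(T,J)$-graph} is a graph whose vertex set is a subset of $G\times J$, with the following structure. Each vertex has three numbered {\bf ports}. Each edge joins two different ports, exactly one of which is {\bf marked}. A port belongs to at most one edge, and it is {\bf loose} if it belongs to none. If $(g,j)$ and $(g',j')$ are adjacent, then $g'\in Tg$. Loops and multiple edges are allowed. The group acts on such graphs by right translations.

The next proposition is a local form of the implication $3a\le2b\Rightarrow a\le b$ of \cite{glasner-liu}. In distributed computing the task it solves is known as sinkless orientation.

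\begin{proposition}
\label{select}
There are a number $R$ and a translation equivariant rule that selects one port at every vertex of every $(T,J)$-graph, so that no edge has both its ports selected and the selection at a vertex depends only on the ball of radius $R$ around it.
\end{proposition}
{\bf Proof.}
Choose a finite $F\subset G$ such that $Tg\subset F$ for more than $0.9|F|$ elements $g\in F$. Fix an order on $F\times J$ and put $L=|F||J|$.

{\it Voting.} For $z\in G$ consider the subgraph induced on $Fz\times J$. If a component of this subgraph is a tree, take its first vertex, in the order transported by $z$, as its root. On each edge of such a component, $z$ votes for the port nearer to the root. An edge receives at most $|F|$ votes. Each vertex now selects its first port that is loose or has more than $|F|/2$ votes, if it has one. No edge gets both its ports selected.

Suppose that the ball of radius $L$ around $v$ induces a tree and has no loose ports. For more than $0.9|F|$ elements $z$ all the neighbors of $v$ lie in $Fz\times J$. The component of $v$ is then a tree, so $z$ gives at least two votes to the ports of $v$. Hence some port of $v$ has more than $0.6|F|$ votes, and $v$ makes a selection.

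{\it Improving.} If a vertex has selected a port of an edge, call the vertex at the other end of this edge its parent. Call a vertex idle if it has no selection. The descendants of an idle vertex $v_0$ form a tree rooted at $v_0$, and different idle vertices have disjoint trees. A port is vacant if neither it nor the port joined to it is selected.

Let $v_0,\dots,v_l$ be a branch of the tree of $v_0$ such that $v_l$ has a vacant port. To shift along this branch means that $v_l$ selects the vacant port and each $v_{i-1}$ selects its own end of the edge previously used by $v_i$. A shift creates neither idle vertices nor vacant ports.

Perform stages $l=0,1,\dots,L$, each consisting of two passes. In the first pass every idle vertex that can do so shifts along a branch of length $l$ to a vacant port that is loose or marked. It takes the first possibility in the lexicographic order of port numbers. In the second pass the same is done with the remaining vacant ports. The shifts of one pass take place in disjoint trees and never claim the same edge.

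We claim that if $v_0$ is idle after stage $l$, then no vertex of depth at most $l$ in its tree has a vacant port. While $v_0$ is idle, the vertices of its tree keep their selections. New vertices can join the tree only through a previously vacant port of the tree. By induction, those joining during stage $l$ have depth greater than $l$. So the vertices of depth $l$ do not change during this stage. A vacant port remaining on one of them would have allowed $v_0$ to shift, which proves the claim.

If $v_0$ were idle at the end, every port of depth at most $L$ in its tree would lead to a parent or to a child. The ball of radius $L$ around $v_0$ would be a tree without loose ports, and $v_0$ would have made a selection at the voting step. So no vertex is idle. All the steps are equivariant and have bounded range. $\black$

\section{Proof of Theorem \ref{transport}}
\label{proof-transport}

We will move many copies of $A$ by discontinuous rules. Each copy reads the same two functions along the orbit, but rounds them off in its own way. As a result, a site causes a discontinuity for at most two copies, and these copies can be placed at that site.

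Fix an open set $B$, a closed set $A'$, and maps $\xi_1,\xi_2:X\lo[0,1]$ vanishing outside $B$. A {\bf wall} is a triple $\omega=(i,t,c)$ with $i\in\{1,2\}$, $t\in G$ and $0<c<1$. A point $x$ lies on $\omega$ if $\xi_i(tx)=c$. Fix also a finite set whose elements are called {\bf exits}.

A {\bf routing} of a finite set $J$ with $n$ {\bf registers} assigns to each $j\in J$ a finite set of walls and a locally constant function $a_j$, defined at the points lying on none of these walls. No number $c$ may occur twice among all the walls of the routing. The function $a_j$ has finitely many values, each of which is either $\emptyset$ or a pair $(t,\rho)$, where $t\in G$ and $\rho$ is a register or an exit. We require:

(R1) if $a_j(x)=(t,\rho)$ then $tx\in B$, and $a_j$ does not take the value $\emptyset$ on $A'$;

(R2) for every $y\in X$ and every register $\rho$ there is at most one pair $(j,t)$ with $a_j(t^{-1}y)=(t,\rho)$.

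\begin{proposition}
\label{halving}
Given a routing $(a_{j,o})$ of $J\times\{1,2,3\}$ with $2n$ registers, there is a routing $(a'_j)$ of $J$ with $n+2$ registers such that every value $a'_j(x)$ involving an exit is one of the values $a_{j,o}(x)$.
\end{proposition}
{\bf Proof.}
For $x\in X$ define a graph $\Gamma(x)$. Its vertices are the pairs $(g,j)$ for which all three values $a_{j,o}(gx)$ are defined and different from $\emptyset$. If $a_{j,o}(gx)=(t,\rho)$, we say that the port $o$ of this vertex occupies $(tg,\rho)$. Number the registers from $1$ to $2n$. By (R2), a register at a given site is occupied by at most one port. Join the ports occupying $(h,2\rho-1)$ and $(h,2\rho)$ by an edge and mark the first of them. Then $\Gamma(x)$ is a $(T,J)$-graph for some $T$ independent of $x$, and $\Gamma(gx)$ is a right translate of $\Gamma(x)$. Take $R$ from Proposition \ref{select} and put $D=R+3$.

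For the walls $\omega=(i,t,c)$ choose pairwise disjoint open intervals $I_\omega\subset(0,1)$ with $c\in I_\omega$. Choose maps $\kappa_\omega:[0,1]\lo[0,D]$ equal to $0$ near $c$ and to $D$ outside $I_\omega$. The cost of a pair $(g,j)$ is the minimum of $D$ and the numbers $\kappa_\omega(\xi_i(tgx))$ over the walls $\omega$ of $(j,1),(j,2),(j,3)$. Attach a leaf of cost $0$ to every loose port of $\Gamma(x)$, and on the resulting graph put
$$u(v)=\min_{v'}\big(\dist(v,v')+{\rm cost}(v')\big)\in[0,D].$$

For each $j\in J$, each $g\in T^{D+2}$ and each wall $\omega=(i,t,c)$ of the given routing, choose a step function $[0,1]\lo[0,D]$ that vanishes near $c$ and is $0.1$-close to $\kappa_\omega$. Do this so that all the jumps of all these functions occur at distinct points of $(0,1)$. The new walls of $j$ are the triples $(i,tg,c')$, where $c'$ is a jump of the corresponding function. Using these step functions in place of $\kappa_\omega$, the index $j$ obtains estimates of the costs on $T^{D+2}\times J$. From them it computes estimates $\tilde u$ of $u$ at $v=(1,j)$ and at the neighbors of $v$, with error at most $0.1$.

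For $x$ lying on no new wall of $j$, define $a'_j(x)$ by the first applicable rule.

(i) If the estimated cost of $v$ is less than $D-1$, take the first wall $\omega=(i,t,c)$ responsible for this and put $a'_j(x)=(t,n+i)$.

(ii) If $v$ is not a vertex of $\Gamma(x)$, put $a'_j(x)=\emptyset$.

(iii) If $\tilde u(v)<D-1$, select the first port of $v$ leading to a vertex $v'$ with $\tilde u(v')=\tilde u(v)-1$. It exists because (i) does not apply.

(iv) Otherwise select the port of $v$ given by Proposition \ref{select} for $\Gamma(x)$.

\noindent
In cases (iii) and (iv) let $(t,\rho)$ be the value of the selected port. Put $a'_j(x)=(t,\lceil\rho/2\rceil)$ if $\rho$ is a register, and $a'_j(x)=(t,\rho)$ if it is an exit.

Let us check that $a'_j$ is locally constant. For $x'$ near $x$ the estimated costs are the same as for $x$, so case (i) persists. Outside case (i) the point $x$ lies on no wall of $(j,1),(j,2),(j,3)$, so case (ii) persists as well. Within $T^{D+2}\times J$, the vertices and edges of $\Gamma(x)$ remain in $\Gamma(x')$, and their ports keep their values. If $(g,j')$ is a new vertex, then $gx$ lies on a wall of some $(j',o)$, and hence its estimated cost is $0$. It can be joined to old vertices only at ports that were loose. Thus some leaves are replaced by other vertices of cost $0$, which does not change $\tilde u$ at $v$ or at the far ends of its three ports. This settles case (iii). In case (iv) there is no leaf within distance $R+1$ of $v$, so the ball of radius $R$ does not change.

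In case (i) we have $\xi_i(tx)\in I_\omega$. Hence $tx\in B$, and the point $tx$ together with $i$ determines $\omega$, and therefore $j$ and $t$. This gives (R2) for the registers $n+1$ and $n+2$. Case (ii) does not occur on $A'$, and (R1) follows.

It remains to show that two adjacent vertices $v,v'$, each using its own estimates, never select the two ports of one edge. If both use (iv), this is Proposition \ref{select}. If $v$ uses (iii), then $u(v')\le u(v)-0.8$ and $u(v')<D-1.9$. The second inequality shows that $v'$ does not use (iv). If $v'$ selected the same edge by (iii), we would get $u(v)\le u(v')-0.8$, contradicting the first inequality. $\black$
\\\\
Since $\lceil n/2\rceil+2<n$ for $n\ge6$, applying the proposition $q$ times turns a routing of $J\times\{1,2,3\}^q$ with at most $5+q$ registers into a routing of $J$ with $5$ registers.
\\\\
{\bf Proof of Theorem \ref{transport}.}
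We may assume that $1\in W$. Let $S=\{s_1,\dots,s_r\}$ and put
$$q=(2r+6)|W|,\qquad M=N|W|3^q,\qquad\delta=\frac1{M|W|}.$$
Let $\capa A<\delta$. Take a map $h_0:X\lo[0,1]$ equal to $1$ on $WA$, whose support has capacity less than $1/M$. By (\ref{uniform}) there is a finite $F\subset G$ with $\sum_{g\in F}h_0(gx)\le|F|/M$ for all $x$. We will take $K=S^LW$, where $L$ is specified below and does not depend on $B$.

Given $B$, choose a closed $C\subset B$ with $KA\subset W^{-1}C$ and a map $\xi_2:X\lo[0,1]$ equal to $1$ on $C$ and to $0$ outside $B$. Put $\xi_1=h_0\xi_2$ and $A'=WA\cap C$. Then $\xi_1=1$ on $A'$ and $A\subset W^{-1}A'$.

{\it A flow.} We describe averaging by a bounded flow and then round the flow off, in the spirit of \cite{marks-unger}. If $g=t_1\cdots t_l$ with $t_j\in S$, then $\xi_1(x)-\xi_1(gx)$ is the sum of the differences $\phi_j(x)-\phi_j(t_jx)$, where $\phi_j(x)=\xi_1(t_1\cdots t_{j-1}x)$. Average this over $g\in F$ and multiply by $M$. We obtain maps $b_1,\dots,b_r\ge0$ such that, with $c_0=M\xi_1$ and $c_i(x)=b_i(s_i^{-1}x)$,
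$$c_0+c_1+\dots+c_r\le b_1+\dots+b_r+1.$$
These maps are linear combinations of translates of $\xi_1$, with coefficients depending only on $F$ and $M$. So they are bounded by an integer $\Theta$ independent of $B$. Put $\eta=1/((r+1)(\Theta+2))$.

A {\bf lane} at $x$ is a pair of integers $(i,j)$ with $0\le i\le r$ and $1\le j\le c_i(x)+2$. Its position is
$$P=(1+\eta)\Big(j+\sum_{i'<i}(c_{i'}(x)+2)\Big).$$
Put $Q_i=b_1(x)+\dots+b_i(x)$ and $Q_0=0$. The positions of different lanes at $x$ differ by at least $1+\eta$, and they do not exceed $Q_r+2r+4$.

Consider a traveller who is in a lane at $x$ and knows estimates $\tilde P,\tilde Q_i$ with error less than $\eta/5$, where $\tilde Q_0=0$. Let $i'\geq 1$ be the least index with $\tilde P\le\tilde Q_{i'}$, or $i'=r+1$ if there is none. Put $j'=\lceil\tilde P-\tilde Q_{i'-1}\rceil\ge1$. If $i'\le r$, then $j'\le b_{i'}(x)+2$, and the traveller moves to the lane $(i',j')$ at $s_{i'}x$. If $i'=r+1$, then $j'\le2r+6$, and the traveller stops at $x$ with the number $j'$.

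Since $1+\eta-4\eta/5>1$, travellers in different lanes at $x$ obtain different pairs $(i',j')$, whatever estimates they use. No move leads to a lane with $i=0$. Going backwards we conclude:

$(*)$ if a traveller starts in a lane $(0,j)$, then its current point, together with its current lane or stopping number, determines $j$ and the whole sequence of its moves.

{\it The first routing.} Put $q'=r(\Theta+2)|W|$ and $L=3^{q'}$. For each pair $(j,l)$, $1\le j\le M$, $1\le l\le L$, take a separate traveller. Starting from $x$, it needs only finitely many of the values $\xi_i(gx)$. It replaces each of them by a fine step function of that value, and computes all its estimates from these replacements. Choose all the jumps, for all travellers, to be distinct points of $(0,1)$. They define the walls of $(j,l)$.

The traveller starts in the lane $(0,j)$ at $x$, provided that $j\le\tilde c_0(x)+1$. It makes $l$ moves, unless it stops earlier. Let $t\in S^L$ be its total displacement. It then takes the first $w\in W$ for which its estimate of $\xi_2(wtx)$ exceeds $1/2$. Put $a_{j,l}(x)=(wt,\rho)$, where $\rho$ is the register (final lane, $w$) or, if the traveller has stopped, the exit (stopping number, $w$). If it cannot start or finds no $w$, put $a_{j,l}(x)=\emptyset$.

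For $x\in A'$ we have $c_0(x)=M$ and $tx\in KA\subset W^{-1}C$, so (R1) holds. By $(*)$, so does (R2). We have obtained a routing with $q'$ registers and $q$ exits.

{\it Reduction.} Apply Proposition \ref{halving} $q'$ times to eliminate the index $l$. This gives a routing of $\{1,\dots,M\}$ with $5$ registers. By $(*)$ and the last assertion of the proposition, its exits also satisfy (R2). Regard them as registers and apply the proposition $q$ more times. We obtain a routing $(a_{\nu,w})$ of $\{1,\dots,N\}\times W$ with $5$ registers and no exits.

Choose pairwise disjoint open intervals $I_\omega\subset(0,1)$ around the numbers $c$ of its walls. Let $V_{\nu,w,t}$ be the set of those $x$ for which either $a_{\nu,w}(x)$ has the form $(t,\rho)$, or $\xi_i(tx)\in I_\omega$ for some wall $\omega=(i,t,c)$ of $(\nu,w)$. These sets are open, and for fixed $(\nu,w)$ they cover $A'$. The sets $tV_{\nu,w,t}$ lie in $B$, and each point belongs to at most $5+2$ of them. The sets $V_{\nu,t}=\bigcup_{w\in W}w^{-1}V_{\nu,w,tw^{-1}}$ have the required properties. $\black$

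\section{Kolmogorov's covers}
\label{kolmogorov}

The families of disjoint closed sets used in this section go back to Kolmogorov \cite{kolmogorov} and Ostrand \cite{ostrand}. They were applied to equivariant maps in \cite{levin}, and with a pointwise count in \cite{meyerovitch}.

Let $\dim(X,G)<d<k/2$, let $f=(f_1,\dots,f_k):X\lo\re^k$ be a map and let $\epsilon>0$. Take a finite open cover $\cU$ such that $\diam U<\epsilon$ and $\diam f_i(U)<\epsilon$ for all $U\in\cU$ and all $i$, and $\sup_\mu\int\ord(\cU,x)\,d\mu<d$. Let $(p_U)$ be a partition of unity with $\supp p_U\subset U$, and put
$$\varphi(x)=|\{U:x\in\supp p_U\}|-1.$$
This function is upper semicontinuous. The largest of the numbers $p_U(x)$ is at least $1/|\cU|$, so {\it at most $\varphi(x)$ of them lie in the interval $(0,1/|\cU|)$}.

By (\ref{uniform}) there is a finite $W_0\subset G$ with
\begin{equation}
\label{w0}
\sum_{g\in W_0}\varphi(gx)<d|W_0|\quad\text{for all }x.
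\end{equation}
Our aim will be to separate points, and for this it suffices to use a subgroup. {\it From now on we replace $G$ by the subgroup generated by $S=W_0\cup W_0^{-1}\cup\{1\}$.} The sum in (\ref{w0}) takes finitely many values, so $\sup_\mu\int\varphi\,d\mu<d$ for the measures invariant under the new $G$.

Let $\Gamma$ be a finite union of open intervals with closures in $(0,1/|\cU|)$. A point $x$ is {\bf $\Gamma$-clean} if no $p_U(x)$ lies in $\Gamma$. Two $\Gamma$-clean points are equivalent if for each $U$ their values of $p_U$ lie in the same component of $[0,1]\setminus\Gamma$. The equivalence classes form a finite family of disjoint closed sets refining $\cU$. A {\bf $\Gamma$-digit} is a map $X\lo\re$ that is constant on each class and takes different values on different classes.

Choose pairwise disjoint closed intervals $I_1,\dots,I_k\subset(0,1/|\cU|)$. Call the open middle third of $I_i$ its gap $\Gamma_i$, and call the two open outer thirds {\bf zones}. By Tietze's theorem there is a $\Gamma_i$-digit $f_i^0$ that is $\epsilon$-close to $f_i$.

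A point $x$ is {\bf $i$-regular} if no $p_U(x)$ lies in $I_i$. This is an open condition, and it fails for at most $\varphi(x)$ indices $i$. Points $x,y$ are {\bf split} if for some $U$ the segment between $p_U(x)$ and $p_U(y)$ contains a zone. We record three properties, the last of which follows from (\ref{w0}).

(K1) Points at distance at least $\epsilon$ are split.

(K2) If $x$ is $i$-regular and $x,y$ are not split, then $f_i^0(x)=f_i^0(y)$.

(K3) For all $x,y$ there are $g\in W_0$ and $i$ such that $gx$ and $gy$ are both $i$-regular.

Now let $W_1,W_2,\dots$ be finite subsets of $G$, chosen one after another. We require $W_n$ to be so invariant that
\begin{equation}
\label{windows}
\sum_{g\in T_nW_n}\varphi(gx)<d|W_n|\ \text{ for all $x$, where }\ T_n=\{1\}\cup W_1^{-1}\cup\dots\cup W_{n-1}^{-1}.
\end{equation}
For $n\ge1$, $i\le k$ and $t\in W_n$ choose a set $\Gamma_{n,i,t}$ consisting of one open interval inside each of the $2k$ zones. We take all these intervals from a family, fixed in advance, whose closures are pairwise disjoint and lie in the zones. Choose a $\Gamma_{n,i,t}$-digit $D_{n,i,t}$. It takes different values at any two $\Gamma_{n,i,t}$-clean points that are split.

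Call $x$ {\bf $(n,i)$-clean} if $x$ is $\Gamma_i$-clean and $t^{-1}x$ is $\Gamma_{n',i,t}$-clean for all $n'\le n$ and $t\in W_{n'}$. Put $\alpha=(k-2d)/(6k)$ and
$$\varphi_n(x)=|\{(i,t):t\in W_n,\ p_U(t^{-1}x)\in\overline{\Gamma_{n,i,t}}\text{ for some }U\}|,$$
$$E_n=\Big\{x:\sum_{g\in W_n}\varphi_n(gx)\ge\alpha|W_n|\Big\}.$$
Let $A(L)$ be the set of points that belong to at least $L/2$ of the sets $E_1,\dots,E_L$. All these sets are closed.

\begin{proposition}
\label{clean}
(1) $\capa A(L)\le2d/(\alpha L)$.

(2) Let $x,y\notin A(L)$. Then there is $n\le L$ such that, for every $\Sigma\subset W_n$ with $|\Sigma|\le4\alpha|W_n|$, there are $g\in W_n\setminus\Sigma$ and $i\le k$ for which $gx$ and $gy$ are both $(n,i)$-clean.
\end{proposition}
{\bf Proof.}
(1) Let $\mu$ be invariant. Since the sets $\overline{\Gamma_{n,i,t}}$ are disjoint, $\sum_n\int\varphi_n\,d\mu\le\int\varphi\,d\mu<d$. Also $\mu(E_n)\le\alpha^{-1}\int\varphi_n\,d\mu$. Hence $\sum_n\mu(E_n)\le d/\alpha$, and (1) follows.

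(2) Take $n\le L$ with $x,y\notin E_n$. Let us count the pairs $(g,i)$, $g\in W_n$, for which $gx$ is not $(n,i)$-clean. Fewer than $\alpha|W_n|$ of them are due to the sets $\Gamma_{n,i,t}$. Each of the others is due to a value $p_U(hx)$, $h\in T_nW_n$, lying either in $\Gamma_i$, with $g=h$, or in $\Gamma_{n',i,t}$, with $n'<n$ and $g=th$. The pair $(h,U)$ determines $(g,i)$. By (\ref{windows}) there are fewer than $d|W_n|$ such pairs. The same count applies to $y$. So fewer than $(2d+2\alpha+4k\alpha)|W_n|\le k|W_n|$ pairs $(g,i)$ are excluded in total. $\black$

\section{Level functions}
\label{level}

Lindenstrauss' level functions \cite{lindenstrauss} measure how long ago an orbit of $\z$ visited a given set. We use instead a distorted distance in the Cayley graph. The distortion is chosen so that nearly shortest paths form no short cycles.

In this section $G$ is generated by $S$ and acts on a space $Y$. An {\bf arrow} is a pair $(g,s)\in G\times S$, drawn from $g$ to $sg$. Given maps $e_s:Y\lo[0,\infty)$, $s\in S$, and a point $y$, the arrow $(g,s)$ is {\bf taut} if $e_s(gy)<1$ and {\bf tight} if $e_s(gy)=0$.

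\begin{proposition}
\label{levels}
Let $\sigma:Y\lo[0,1]$ be a map and let $R,L$ be positive integers. There are maps $u:Y\lo\re$ and $e_s:Y\lo[0,\infty)$ such that for every $y\in Y$:

(1) if $e_s(y)<1$ then $1\le u(y)-u(sy)\le2$;

(2) the taut arrows, taken as undirected edges, form no cycle of length at most $L$;

(3) if $\sigma(y)=0$ and $\sigma(gy)=1$ for some $g\in S^R$, then $e_s(y)=0$ for some $s$.
\end{proposition}
{\bf Proof.}
We first find increasing homeomorphisms $\gamma_s$ of $\re$ with $1.2\le\gamma_s(t)-t\le1.8$, such that no nontrivial reduced word of length at most $L$ in the letters $\gamma_s^{\pm1}$ has a fixed point in $[0,3R]$. The letters $\gamma_s$, $s\in S$, are treated as independent.

Take distinct integers $a_s$ and define M\"obius maps $m_s^\kappa$ by
$$\frac1{m_s^\kappa(z)-a_s}=\frac1{z-a_s}-\kappa.$$
For $\kappa=7$, each nonzero power of $m_s^\kappa$ sends $\{|z-a_s|>1/3\}\cup\{\infty\}$ into $\{|z-a_s|<1/3\}$. So these maps generate a free group. Let $w$ be a nontrivial reduced word and $w^\kappa$ its value at the maps $m^\kappa_s$. Then $w^\kappa(z)-z$ is a nonzero rational function of $(\kappa,z)$, with denominator equal to $1$ at $\kappa=0$. Hence it equals $\kappa^j(P_w(z)+O(\kappa))$, locally uniformly in $z$, for some $j$ and some nonzero polynomial $P_w$.

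Choose a large $z_0$ that is not a root of any $P_w$ with $w$ of length at most $L$. In the coordinate $t$ given by $z=z_0+\frac23\kappa z_0^2t$, the map $m_s^\kappa$ converges as $\kappa\to0$, uniformly on bounded sets, to the translation by $\frac32(z_0-a_s)^2/z_0^2$. This number is close to $\frac32$. For small $\kappa>0$ let $\gamma_s$ be $m_s^\kappa$, written in the coordinate $t$, on $[-2L,3R+2L]$, and extend it by translations outside this interval. These maps are as required.

Put $u_0=3R(1-\sigma)$ and
$$u(y)=\min\ \gamma_{s_1}\circ\dots\circ\gamma_{s_l}\big(u_0(s_l\cdots s_1y)\big),$$
where the minimum is taken over $l\ge0$ and $s_1,\dots,s_l\in S$. Only $l\le3R$ matters, so $u$ is a map to $[0,3R]$. It satisfies $u(y)=\min\{u_0(y),\min_s\gamma_s(u(sy))\}$. Put
$$e_s(y)=\big(\gamma_s(u(sy))-u(y)\big)/\tau,$$
where $0<\tau\le0.2$. Then (1) holds. In (3) we have $u(y)\le1.8R<u_0(y)$, so some $e_s(y)$ vanishes.

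Finally, a cycle of taut arrows spells a word in the letters $\gamma_s^{\pm1}$. This word is reduced, because two arrows with the same label and the same head, or the same tail, coincide. If the length of the cycle is at most $L$, the word moves a value of $u$ by an amount that tends to $0$ with $\tau$, uniformly in $y$. For small $\tau$ this is impossible, which proves (2). $\black$
\\\\
Let $m\ge10$ and write $\|t\|_m=\dist(t,6m\z)$. Let ${\sf M}_m$ be the set of points $y$ such that $\|u(y)\|_m<2$ and the site $1$ is the middle of a directed path of $2m$ taut arrows. Let ${\sf M}_m^0\subset{\sf M}_m$ be defined in the same way, with $\|u(y)\|_m\le1$ and tight arrows. The first set is open and the second is closed.

\begin{proposition}
\label{markers}
(1) If $W\subset G$ is finite and $|S^mW|\le L$, then for every $y$
$$|\{g\in W:gy\in{\sf M}_m\}|\le|S|^2|S^mW|/(m-1).$$

(2) Every directed path of $8m$ tight arrows contains a site $g$ with $gy\in{\sf M}_m^0$.
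\end{proposition}
{\bf Proof.}
(1) The taut arrows inside $S^mW$ form a forest. Call an arrow crossing if some multiple of $6m$ is at most the value of $u$ at its tail and greater than the value at its head. Delete the crossing arrows, and call a component of the remaining forest large if it has at least $m-1$ sites. The number of crossing arrows joining two large components does not exceed the number of large components, which is at most $|S^mW|/(m-1)$.

Let $g\in W$ and $gy\in{\sf M}_m$. Along the corresponding path $u$ decreases and stays within $2m+2$ of a multiple of $6m$. So the path has exactly one crossing arrow, and its tail is at most two steps away from $g$. This arrow joins two large components, and it accounts for at most $|S|^2$ sites $g$.

(2) Along the middle $6m$ arrows $u$ decreases by at least $6m$, in steps of at most $2$. So at one of their sites $\|u\|_m\le1$. $\black$
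\\\\
Applying (1) to $SW$ we see that if $|S^{m+1}W|\le\min\{2|W|,L\}$, then
\begin{equation}
\label{sparse}
|\{g\in W:gy\in S{\sf M}_m\}|\le2|S|^3|W|/(m-1).
\end{equation}

\section{Proof of Theorem \ref{main}}
\label{proof-main}

For $\epsilon>0$, the maps $f$ for which all the fibers of $f^G$ have diameter less than $\epsilon$ form an open set. By the Baire category theorem it suffices to show that these sets are dense. Maps into the open cube are dense, and their small perturbations stay in the cube. So it is enough, in the setting of Section \ref{kolmogorov}, to find a map $\psi:X\lo\re^k$ that is $2\epsilon$-close to $f$ and such that $\psi^G(x)=\psi^G(y)$ implies $\dist(x,y)<\epsilon$.

Fix $m\ge10$ with $2|S|^3/(m-1)\le\alpha$, and put
$$m'=2\cdot10^6|S|^{8m+3},\qquad \ell=8m+1+14m',\qquad\delta_0=\min\{\alpha,\,1/(10|S|^\ell)\}.$$
All the sets $W_n$ will satisfy (\ref{windows}) and $|S^{m+1}W_n|\le2|W_n|$.
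\\\\
{\bf Step 1. Flags.} We first make the exceptional points visible to every point of their fiber. Choose $L_1$ so that $|S|^{16m+2}\cdot2d/(\alpha L_1)<\delta_0$. Choose $W_1,\dots,W_{L_1}$ and put $A_1=A(L_1)$. By Proposition \ref{clean}(1), the set $S^{8m}A_1$ has a closed neighborhood $Z_0$ such that $Z=S^{8m+2}Z_0$ has capacity less than $\delta_0$.

Take a map $X\lo[0,1]$ equal to $0$ on $S^{8m}A_1$ and to $1$ outside $Z_0$. By (\ref{uniform}) there is $R$ such that no set $S^Rx$ is contained in $Z_0$. Apply Proposition \ref{levels} on $X$ to this map, this $R$, and $L\ge\max_{n\le L_1}|S^{m+1}W_n|$. For $x\in A_1$ a directed path of $8m$ tight arrows starts at the site $1$. Hence $gx\in{\sf M}_m^0$ for some $g\in S^{8m}$.

Choose a map $q:X\lo[0,1]$ equal to $1$ on $S({\sf M}_m^0\cap S^{8m}A_1)$, with support in the open set $S({\sf M}_m\cap\inte Z_0)$. By (\ref{sparse}), for all $x$ and $n\le L_1$,
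\begin{equation}
\label{flags}
|\{g\in W_n:q(gx)\ne0\}|\le\alpha|W_n|.
\end{equation}
The level function used here will not be needed again.

Put $f_i^1=f_i^0+\eta_0q$. Here $0<\eta_0<\epsilon/2$ is smaller than any nonzero difference between values of one $f_i^0$ at $\Gamma_i$-clean points. Let $\pi=(f^1)^G$ and $Y=\pi(X)$, with the shift action that makes $\pi$ equivariant.

Suppose that $x\in A_1$ and $\pi(y)=\pi(x)$. There is $g\in S^{8m}$ such that $q=1$ on $W_0gx$. By (K3), for some $w\in W_0$ and some $i$ both $wgx$ and $wgy$ are $\Gamma_i$-clean. The equality $f_i^1(wgx)=f_i^1(wgy)$ then forces $q(wgy)=1$. Thus $y\in S^{8m+2}\inte Z_0$.

So $\pi(A_1)$ is disjoint from the compact set $\pi(X\setminus S^{8m+2}\inte Z_0)$. Choose $\sigma:Y\lo[0,1]$ equal to $1$ on a neighborhood of the first set and to $0$ on the second. We regard functions on $Y$ and subsets of $Y$ also as functions on $X$ and subsets of $X$, by means of $\pi$. Note that $Z$ contains $\supp q$ and the set $\{\sigma>0\}$.
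\\\\
{\bf Step 2. The set to be transported.} Choose a finite $W\ni1$ so invariant that $W'=S^\ell W$ satisfies
\begin{equation}
\label{wprime}
|SW'|\le(1+\delta_0)|W|\quad\text{and}\quad|\{g\in W':gx\in Z\}|\le\delta_0|W'|\ \text{ for all }x.
\end{equation}
Let $\delta$ be given by Theorem \ref{transport} for $W'$ and $N=|\cU|$. Choose $L_2\ge L_1$ with $2d/(\alpha L_2)<\delta$. Since $\capa Z<\alpha$, we can choose the sets $W_n$, $L_1<n\le L_2$, so that (\ref{flags}) holds for them too. Put
$$A_2=A(L_2)\cap\{\sigma=1\}.$$
Let $K$ be given by Theorem \ref{transport} for $A_2$.
\\\\
{\bf Step 3. Places for recording.} Apply Proposition \ref{levels} on $Y$ to $\sigma$, with $R$ such that $W'K\subset S^R$ and with $L$ at least $|SW'|$ and all $|S^{m+1}W_n|$, $n\le L_2$. From now on $u$, $e_s$, ${\sf M}_m$, ${\sf M}^0_m$ and ${\sf M}_{m'}$ refer to this application.

Choose an open set $O\subset Y$ containing $S{\sf M}_m^0$, and a map $\chi:Y\lo[0,1]$ equal to $0$ on a neighborhood of $\overline O$ and to $1$ outside $S{\sf M}_m$. By (\ref{sparse}), for all $x$ and $n\le L_2$,
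\begin{equation}
\label{chi}
|\{g\in W_n:\chi(gx)\ne1\}|\le\alpha|W_n|.
\end{equation}

Let $x\in X$. A site $g$ is {\bf quiet} if $gx\in O$, $\sigma(gx)<1$, and $gx$ is $i$-regular for some $i$. A {\bf track} from $g$ is a path $g=g_0,g_1,\dots,g_{7m'}$, with $g_j=s_jg_{j-1}$, such that
$$e_{s_j}(g_{j-1}x)<1/4\quad\text{and}\quad e_s(g_{j-1}x)>7/8\ \text{ for all }s\ne s_j.$$
If a track exists, it is unique and its sites are distinct. We then say that $g$ {\bf hears} the sites $g_j$ with $m'\le j\le7m'$.

Let $B$ be the set of points $x\in X$ with the following three properties.

(B1) $\|u(x)\|_{m'}<3/2$.

(B2) $S^{7m'}x$ does not meet $\supp q$.

(B3) There are a set $H\subset G$ with $1\in H$ and $|H|\le12$, and a set $\Lambda$ of $168$ quiet sites having tracks, such that:
\begin{itemize}
\item each $g\in\Lambda$ hears all the sites of $H$;
\item every other site $h$ heard by some $g\in\Lambda$ satisfies $\|u(hx)\|_{m'}>7/4$;
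\item the elements $hg^{-1}$, $(h,g)\in H\times\Lambda$, are pairwise distinct.
\end{itemize}
All these conditions are open, so $B$ is open.

\begin{proposition}
\label{enough}
$KA_2\subset(W')^{-1}B$.
\end{proposition}
{\bf Proof.}
Let $x\in KA_2$. By Proposition \ref{levels}(3), every $g\in W'$ with $gx\notin Z$ is the tail of a tight arrow. Call $g\in W'$ bad if $gx\in Z$ or if $g$ is the tail of at least two taut arrows. The taut arrows with tails in $W'$ form a forest inside $SW'$, so there are fewer than $|SW'|$ of them. By (\ref{wprime}), the number of tails of at least two taut arrows is at most $|SW'|-|W'|+\delta_0|W'|$. Hence there are at most $5\delta_0|W|$ bad sites. By the choice of $\delta_0$, for at least $|W|/2$ sites $g'\in W$ the set $S^\ell g'$ contains no bad site.

Take such a $g'$. Each site of $S^\ell g'$ is the tail of exactly one taut arrow, and this arrow is tight. By Proposition \ref{markers}(2) and (K3), the set $S^{8m+1}g'$ contains a quiet site $g$. The set $S^{14m'}g$ contains no bad site. So $g$ has a track, and the track can be continued by $m'$ more tight arrows. In this way we get at least $|W|/(2|S|^{8m+1})$ different quiet sites $g$.

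For each of them let $H(g)$ consist of the sites $h$ heard by $g$ with $\|u(hx)\|_{m'}<2$. Along the heard part of the track, $u$ decreases in steps between $1$ and $2$, by a total between $6m'$ and $12m'$. Therefore $|H(g)|\le12$, and $H(g)$ contains a site with $\|u\|_{m'}\le1$. Also $hx\in{\sf M}_{m'}$ for all $h\in H(g)$.

By Proposition \ref{markers}(1), there are at most $2|S|^2|W|/(m'-1)$ possibilities for the first site of $H(g)$ along the track. By the choice of $m'$, one of them occurs for more than $12\cdot144\cdot168$ sites $g$. Two tracks that meet coincide from then on, until one of them ends. So for these $g$ the set $H(g)$ is determined by its cardinality. Hence at least $144\cdot168$ of them have the same set $H(g)=H$.

An equality $h_1g_1^{-1}=h_2g_2^{-1}$ with $h_1,h_2\in H$ implies $g_2\in g_1H^{-1}H$. So we can choose greedily $168$ of these sites for which all the elements $hg^{-1}$ are distinct. Take $h\in H$ with $\|u(hx)\|_{m'}\le1$. Then $h\in W'$, and $S^{7m'}h$ contains no bad site. Translating the sites on the right by $h^{-1}$, we see that $hx\in B$. $\black$
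\\\\
By Theorem \ref{transport} we obtain open sets $V_{U,t}$, indexed by $U\in\cU$ and by finitely many $t\in G$. Choose maps $\beta_{U,t}\ge0$ that are positive exactly on $V_{U,t}$, and define a vector-valued map $v$ on $X$ by
$$v_{U,t}(z)=p_U(t^{-1}z)\,\beta_{U,t}(t^{-1}z).$$
The vector $v(z)$ is nonnegative, has at most $7$ nonzero coordinates, and vanishes for $z\notin B$.
\\\\
{\bf Step 4. The map $\psi$.} For $a\in S^{7m'}$ choose vectors $\lambda_a$ of the same dimension as $v$, so that all their coordinates are positive and algebraically independent. Let $\theta:[0,\infty)\lo[0,1]$ be a map equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Put
$$\Pi(x)=\sum_{l=m'}^{7m'}\ \sum_{s_1,\dots,s_l\in S}\ \Big(\prod_{j=1}^l\theta\big(e_{s_j}(s_{j-1}\cdots s_1x)\big)\Big)\,\big\langle\lambda_{s_l\cdots s_1},\,v(s_l\cdots s_1x)\big\rangle\ \ge0,$$
and define $\psi=(\psi_1,\dots,\psi_k)$ by
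$$\psi_i(x)=f_i^0(x)+\eta_0q(x)+\chi(x)\sum_{n\le L_2}\sum_{t\in W_n}\eta_{n,t}D_{n,i,t}(t^{-1}x)-\eta_*\Pi(x).$$
The positive numbers $\eta_{n,t}$ are chosen in order of increasing $n$, and $\eta_*>0$ is chosen last. A digit takes finitely many values on clean points. So, if these numbers decrease fast enough, the following holds.

(P1) Suppose that $x$ and $y$ are $(n,i)$-clean, that $q=0$ and $\chi=1$ at both points, and that $\psi_i(x)=\psi_i(y)$. Then $D_{n,i,t}(t^{-1}x)=D_{n,i,t}(t^{-1}y)$ for all $t\in W_n$.

If moreover they are small enough, then $\psi$ is $2\epsilon$-close to $f$ and as close to $f^1$ as we wish. Then $\psi^G(x)=\psi^G(y)$ forces $\pi(x)$ and $\pi(y)$ to be close in $Y$, uniformly in $x,y$. Hence we may assume:

(P2) Suppose that $\psi^G(x)=\psi^G(y)$. Then the values of $u$, and of each $e_s$, at $x$ and $y$ differ by less than $1/8$. If $x\in O$ then $\chi(y)=0$. If $x\in A_1$ then $\sigma(y)=1$.
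\\\\
{\bf Step 5. Separation.} We first show:

$(\dagger)$ if $\psi^G(x)=\psi^G(y)$ and $x,y$ are split, then $\sigma(x)=\sigma(y)=1$ and one of the points $x,y$ lies in $A_2$.

Let $L$ be $L_1$ or $L_2$ and suppose that $x,y\notin A(L)$. Take $n$ from Proposition \ref{clean}(2). Let $\Sigma$ be the set of $g\in W_n$ such that $q\ne0$ or $\chi\ne1$ at one of the points $gx,gy$. By (\ref{flags}) and (\ref{chi}), $|\Sigma|\le4\alpha|W_n|$. So there are $g\in W_n$ and $i$ such that (P1) applies to $gx$ and $gy$. Taking $t=g$, we see that $x$ and $y$ are $\Gamma_{n,i,g}$-clean and $D_{n,i,g}(x)=D_{n,i,g}(y)$. This is impossible for split points. Thus one of $x,y$ lies in $A(L_1)=A_1$, and one of them lies in $A(L_2)$. Now $(\dagger)$ follows from (P2).

Next we show:

$(\dagger\dagger)$ if $\psi^G(x)=\psi^G(y)$ and $v(x)\ne0$, then $v(x)=v(y)$.

We have $x\in B$. Take $H$ and $\Lambda$ from (B3), and let $g\in\Lambda$, with $gx$ being $i$-regular. Since $\sigma(gx)<1$, the points $gx$ and $gy$ are not split, by $(\dagger)$. So $f_i^0(gx)=f_i^0(gy)$ by (K2). By (P2), $\chi(gx)=\chi(gy)=0$. Since $g$ hears the site $1$, we have $g\in S^{7m'}$, and so $q(gx)=0$ by (B2). The equality $\psi_i(gx)=\psi_i(gy)$ therefore reads
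\begin{equation}
\label{slot}
\eta_*\Pi(gy)=\eta_*\Pi(gx)+\eta_0q(gy).
\end{equation}

By (P2), in both $\Pi(gx)$ and $\Pi(gy)$ the product of the factors $\theta$ is $1$ for the initial segments of the track from $g$, and $0$ for all other words. If $h\notin H$ is heard by $g$, then $\|u\|_{m'}>3/2$ at both $hx$ and $hy$, and so $v(hx)=v(hy)=0$ by (B1). Hence
$$\Pi(gx)=\sum_{h\in H}\langle\lambda_{hg^{-1}},v(hx)\rangle,\qquad\Pi(gy)=\sum_{h\in H}\langle\lambda_{hg^{-1}},v(hy)\rangle.$$
The first sum is positive because $1\in H$ and $v(x)\neq 0$. By (\ref{slot}) the second is positive too. So $hy\in B$ for some $h\in H$, and (B2) for the point $hy$ gives $q(gy)=0$. Now (\ref{slot}) yields
$$\sum_{h\in H}\langle\lambda_{hg^{-1}},\,v(hx)-v(hy)\rangle=0\quad\text{for all }g\in\Lambda.$$
The vectors $v(hx)-v(hy)$, $h\in H$, have altogether at most $12\cdot14=168$ nonzero coordinates. We have $168$ linear equations for these coordinates. By (B3), their coefficients are distinct members of an algebraically independent set, so the system has full column rank. Hence all the vectors $v(hx)-v(hy)$ vanish, and $h=1$ gives $(\dagger\dagger)$.

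Finally, suppose that $\psi^G(x)=\psi^G(y)$ and $\dist(x,y)\ge\epsilon$. By (K1) and $(\dagger)$ we may assume that $x\in A_2$. Choose $U$ with $p_U(x)>0$ and $t$ with $x\in V_{U,t}$. Then $v_{U,t}(tx)>0$. Applying $(\dagger\dagger)$ to $tx$ and $ty$, we get $v_{U,t}(ty)>0$, and hence $p_U(y)>0$. So $x$ and $y$ both lie in $U$, contrary to $\diam U<\epsilon$. The theorem is proved. $\black$

\end{document}
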